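\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\dbar}{\overline\partial}
\newcommand{\ddb}{i\partial\overline\partial}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\II}{{\rm II}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[A spectral gap and a Bergman kernel estimate]{A spectral gap and a Bergman kernel estimate for nonpositively curved K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold with nonpositive sectional curvature, or merely without focal points, whose universal cover has no Euclidean factor. We prove that the $\dbar$-Laplacian of the cover has a spectral gap on $(n,q)$-forms for $q\geq 1$. This gives a lower bound for the Bergman kernel that needs no positive line bundle. For complex surfaces of nonpositive curvature we prove that $X$ is K\"ahler hyperbolic in the sense of Gromov. Without a group action, we give a necessary and sufficient condition for a uniform lower bound of the Bergman kernel, with an explicit estimate.
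\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(L,e^{-\phi})$ be a Hermitian holomorphic line bundle over an $n$-dimensional K\"ahler manifold $(M,\omega)$. Put $\Theta:=\ddb\phi$ and $dV:=\omega^n/n!$. The \emph{Bergman kernel form} is
\begin{equation}
{\rm K}_\phi=k_\phi\,dV,\qquad k_\phi(x):=\sup_{u\in H^0(M,K_M+L)}\frac{|u(x)|^2}{\int_M|u|^2dV},
\end{equation}
where the norms include $e^{-\phi}$. Where $k_\phi>0$, the \emph{Bergman metric} is
$$
\omega^B_\phi:=\Theta-\Ric\,\omega+\ddb\log k_\phi .
$$
We write $k_0$ and $\omega_0^B$ when $L$ is the trivial bundle.

For positive $L$ and $\omega=\Theta$, Wang \cite{Wang} obtained an explicit version of Tian's lower bound \cite{Tian} from an upper bound on the sectional curvature and the absence of short closed geodesics. Testorf \cite{Testorf} recently gave sharper forms. These bounds are multiples of $\Theta^n$, so they disappear when $L$ degenerates. The source of the method is an older question of Greene and Wu \cite{GW}: when does the curvature of $M$ alone produce holomorphic $n$-forms? Here one has to work on the universal cover, since a compact ball quotient may have none.

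If $M$ is complete and simply connected with negatively pinched curvature, then $k_0$ is bounded below \cite{GW} and $\omega_0^B$ is equivalent to $\omega$ \cite{WY}; see also \cite{CZ}. Gromov \cite{Gromov} calls a compact manifold \emph{K\"ahler hyperbolic} if some K\"ahler form lifts to the differential of a bounded $1$-form on the universal cover. He proves that the Laplacian of the cover then has a spectral gap. This applies to negative curvature and to locally symmetric manifolds of noncompact type. In nonpositive curvature the natural primitive may grow linearly. That is enough for the vanishing theorems of Cao--Xavier \cite{CX} and Jost--Zuo \cite{JZ}, but it gives no gap, as flat tori show. We prove that flat factors are the only obstruction.

\medskip

\noindent
\textbf{Theorem A.} \emph{Let $X$ be a compact K\"ahler surface with nonpositive sectional curvature, and let $M$ be its universal cover. Then $X$ is K\"ahler hyperbolic if and only if $M$ has no Euclidean de Rham factor. In that case the Bergman metric $\omega^B_0$ of $M$ is the lift of a K\"ahler form on $X$, and it is the differential of a bounded $1$-form.}

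\medskip

In any dimension we obtain the gap under a weaker hypothesis, which does not fix the sign of the curvature. A manifold has \emph{no focal points} if $|Y(t)|$ is strictly increasing for $t>0$ whenever $Y$ is a nonzero Jacobi field with $Y(0)=0$. Distance functions on its universal cover are then convex. Nonpositive curvature implies this condition.

\medskip

\noindent
\textbf{Theorem An.} \emph{Let $X$ be an $n$-dimensional compact K\"ahler manifold without focal points, whose universal cover $(M,\omega)$ has no Euclidean de Rham factor. There is $c>0$ such that the following hold for every $(L,e^{-\phi})$ on $M$ with $0\leq\Theta\leq\omega$, the trivial bundle included.}
\begin{enumerate}
\item \emph{$\|\dbar\alpha\|^2+\|\dbar^*\alpha\|^2\geq c\|\alpha\|^2$ for all compactly supported $L$-valued $(n,q)$-forms $\alpha$ with $q\geq1$.}
\item \emph{$k_\phi\geq c$ and $c\,\omega\leq\omega^B_\phi\leq c^{-1}\omega$.}
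\item \emph{The kernel of the Bergman projection has norm at most $c^{-1}e^{-c\,d(x,y)}$ at $(x,y)$.}
\end{enumerate}

\medskip

\noindent
\textbf{Remark.} \emph{By (1) and the Hodge star, zero is not in the spectrum of the Laplacian on $(p,0)$-forms for $p<n$. A Euclidean factor forces $k_0=0$, so (2) needs the hypothesis. By (2), $K_X$ is ample, and Atiyah's index theorem \cite{Atiyah} then gives $\chi(X,K_X)=\int_X{\rm K}_0>0$. In nonpositive curvature the ampleness follows from Wu--Zheng \cite{WZ} and Liu \cite{Liu}, and its relation to Kobayashi hyperbolicity is studied in \cite{NP}. The closest earlier result to (1) is the gap theorem of Bei--Diverio--Eyssidieux--Trapani \cite{BDET}, which assumes a big and nef class on $X$ with a bounded primitive on $M$. We use instead a form that is not invariant under the deck group.}

\medskip

The constant in Theorem An comes from a compactness argument. In nonpositive curvature the bound for $k_\phi$ can be made explicit, and the group is not needed.

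\medskip

\noindent
\textbf{Theorem B.} \emph{Let $(M,\omega)$ be a complete simply connected K\"ahler manifold with sectional curvature in $[-1,0]$, and let $0\leq\Theta\leq\omega$. Then $\inf_Mk_\phi>0$ if and only if there are $R\geq1$ and $0<\delta\leq1$ with
\begin{equation}\label{eq:mass}
\int_{B(y,R)}(\Theta-\Ric\,\omega)^n\geq\delta\qquad\text{for all }y\in M .
\end{equation}
In that case $\omega^B_\phi$ is uniformly equivalent to $\omega$, and
$$
k_\phi\geq\exp\Big(-\exp\big(e^{C_nR^2}\delta^{-2}\big)\Big),
$$
where $C_n$ depends only on $n$.}

\medskip

\noindent
\textbf{Remark.} \emph{Thus the Monge--Amp\`ere mass of $K_M+L$ replaces that of $L$, and it is needed only on a relatively dense set. For $n\geq3$ we do not prove that $X$ is K\"ahler hyperbolic, nor do we prove a gap on $(p,q)$-forms with $0<p,q<n$. The proof of Theorem A uses the fact that a totally real plane spans the tangent space over $\mathbb C$, which is special to $n=2$.}

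\section{A Logvinenko--Sereda type inequality}

In this section $M$ is complete, its injectivity radius is infinite, and $|\sec|\leq1$. Constants $C$ depend only on $n$. For a real $2$-form $\theta$ put $\theta[a]:=\theta(a,Ja)$. This depends only on the $(1,1)$-part of $\theta$, and
$$
\omega[a]=|a|^2,\qquad 2\,\ddb f[a]=\nabla^2f(a,a)+\nabla^2f(Ja,Ja).
$$
We omit $dV$ from integrals of functions.

Write a compactly supported $L$-valued $(n,q)$-form, $q\geq 1$, as $\alpha=\gamma\wedge\omega^q/q!$, with $\gamma$ of type $(n-q,0)$. Then $|\alpha|=|\gamma|$ and $|\dbar^*\alpha|=|\partial^\phi\gamma|$, where $\partial^\phi$ is the $(1,0)$-part of the Chern connection. The form
$$
T:=i^{(n-q)^2}\gamma\wedge\bar\gamma\,e^{-\phi}\wedge\omega^{q-1}/(q-1)!
$$
is positive, and $\omega\wedge T=q|\gamma|^2dV$. The Bochner--Kodaira formula (see \cite{Bern}) reads
\begin{equation}\label{eq:BK}
E(\alpha):=\|\dbar\alpha\|^2+\|\dbar^*\alpha\|^2=\|\dbar\gamma\|^2+\int\Theta\wedge T .
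\end{equation}
We write $E_\psi$ when $\phi$ is replaced by $\phi+\psi$. The term $\|\dbar\gamma\|^2$ will be used to spread positivity from a small set to all of $M$.

\begin{definition}
A measurable function $m:M\to[0,1]$ is $(R,\delta)$-thick if $\int_{B(y,R)}m\geq\delta$ for all $y\in M$. It is thick if this holds for some $R,\delta>0$.
\end{definition}

Inequalities of the following kind go back to Logvinenko--Sereda \cite{LS} and Luecking \cite{Luecking}; see \cite{Christ} for related $\dbar$-estimates on $\mathbb C$. Let $H(R)$ be the heat kernel of real hyperbolic $2n$-space at time $1$ and distance $R$. It decreases in $R$, and $H(R)\geq e^{-CR^2}$ for $R\geq1$ by \cite{DM}.

\begin{lemma}\label{le:LS}
Let $m$ be $(R,\delta)$-thick and let $\tr_\omega\Theta\leq A$ with $A\geq0$. Then every compactly supported $L$-valued $(p,0)$-form $\gamma$ satisfies
$$
\|\gamma\|^2\leq\Lambda\Big(\|\dbar\gamma\|^2+\int m|\gamma|^2\Big),\qquad \Lambda:=\exp\frac{4(A+2n^2)}{\delta H(R)} .
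$$
\end{lemma}

\begin{proof}
Put $\eta:=\delta H(R)$. The heat kernel of $M$ is at least the hyperbolic one \cite{CY}, so $e^{\Delta}m\geq\eta$. Hence $\varphi:=\int_0^1e^{t\Delta}m\,dt$ satisfies
$$
0\leq\varphi\leq1,\qquad\Delta\varphi=e^\Delta m-m\geq\eta-m .
$$
For a compactly supported section of a Hermitian holomorphic vector bundle $F$,
$$
\|\dbar\gamma\|^2=\|\nabla^{1,0}\gamma\|^2-\int\langle(\tr_\omega\Theta_F)\gamma,\gamma\rangle .
$$
Take $F=\Lambda^{p,0}\otimes L$, for which $\tr_\omega\Theta_F\leq A+2n^2-1$. Multiply its metric by $e^{s\varphi}$, where $s:=2(A+2n^2)/\eta$. This is justified by approximation, since $\varphi$ is continuous and lies in $W^{2,2}_{\rm loc}$. We get
$$
\int|\dbar\gamma|^2e^{s\varphi}\geq\int\Big(\frac s2\Delta\varphi-A-2n^2+1\Big)|\gamma|^2e^{s\varphi}\geq\int\Big(1-\frac s2m\Big)|\gamma|^2e^{s\varphi}.
$$
The lemma follows with $\Lambda=e^{2s}$.
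\end{proof}

Now assume $0\leq\Theta\leq\omega$. We use a standard consequence of bounded geometry (see \cite[Section 2]{WY} for the charts). There is $\varrho=\varrho(n)\in(0,1)$ such that every ball $B(x,\varrho)$ has $C$-bi-Lipschitz holomorphic coordinates $z$ centred at $x$, and a holomorphic frame $e$ of $K_M+L$ with $\|\log|e|\|_{C^1}\leq C$. By Cauchy's estimates, holomorphic sections satisfy
\begin{equation}\label{eq:cauchy}
|u(x)|^2+|\nabla u(x)|^2\leq C\int_{B(x,\varrho/7)}|u|^2 .
\end{equation}
In particular $k_\phi\leq C$. The next lemma is a form of Tian's peak section method \cite{Tian}.

\begin{lemma}\label{le:peak}
There is $N=N(n)\geq20$ with the following property. Fix $x$ and put $r:=d(x,\cdot)$. Let $\psi$ be smooth and bounded, with $Nr^2/6\leq\psi\leq Nr^2$ on $B(x,1)$. Assume that
\begin{equation}\label{eq:apriori}
\int_{B(x,1)}|\alpha|^2e^{-\psi}\leq2E_\psi(\alpha)
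\end{equation}
for all compactly supported $L$-valued $(n,1)$-forms. Put $\Psi:=\sup\psi$. Then at $x$,
$$
k_\phi\geq C^{-1}e^{-\Psi},\qquad C^{-1}e^{-\Psi}\omega\leq\omega_\phi^B\leq Ce^{\Psi}\omega .
$$
\end{lemma}

\begin{proof}
Let $P$ be an affine function of $z$ whose coefficient vector has norm one. Let $\chi$ be a cutoff function supported in $B(x,\varrho)$, equal to $1$ on $B(x,\varrho/2)$, with $|\nabla\chi|\leq C$. Put $f:=\dbar(\chi Pe)$. Since $M$ is complete, \eqref{eq:apriori} and H\"ormander's duality argument show that $\dbar v=f$ is solvable, and that the minimal solution satisfies
$$
\int|v|^2e^{-\psi}\leq2\int|f|^2e^{-\psi}\leq Ce^{-N\varrho^2/24}.
$$
So $u:=\chi Pe-v$ is holomorphic and $\|u\|^2\leq Ce^\Psi$. On $B(x,\varrho/7)$ the section $v$ is holomorphic and $\psi\leq N\varrho^2/49$. By \eqref{eq:cauchy}, the squared norm of its $1$-jet at $x$ is at most $Ce^{-N\varrho^2/49}$.

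For large $N$, the linear map sending $P$ to the $1$-jet of $u/e$ is therefore within $1/2$ of the identity. Thus every unit $1$-jet at $x$ is attained by a section with $\|u\|^2\leq Ce^\Psi$. This bounds $k_\phi(x)$ from below. Up to a fixed factor,
$$
\omega^B_\phi[a]=k_\phi(x)^{-1}\sup\{|\nabla_au(x)|^2:\ u(x)=0,\ \|u\|=1\},
$$
so the remaining bounds follow from this and \eqref{eq:cauchy}.
\end{proof}

Fix this $N$. We will apply the lemma to the weights
\begin{equation}\label{eq:psi}
\psi:=\frac Nt(1-e^{-t\tau}),\qquad\ddb\psi=Ne^{-t\tau}\big(\ddb\tau-t\,i\partial\tau\wedge\dbar\tau\big),
\end{equation}
where $0<t\leq1/8$ and $\tau$ is either $\sqrt{1+r^2}-1$ or $\log(1+r^2)$. In both cases $r^2/3\leq\tau\leq r^2$ on $B(x,1)$. Hence $\psi$ has the required size on $B(x,1)$, and $\Psi\leq N/t$.

\section{Rank rigidity and a bounded primitive}

In this section $X$ and $M$ are as in Theorem An. After multiplying $\omega$ by a constant $\geq1$ we may assume $|\sec|\leq1$. Every distance function $r$ on $M$, or on a factor of $M$, then satisfies
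\begin{equation}\label{eq:hess}
0\leq\nabla^2r\leq\coth r\cdot(g-dr^2).
\end{equation}

\begin{proposition}\label{pr:beta}
There are a smooth bounded $1$-form $\beta$ on $M$ and a thick function $m$ such that $d\beta[a]\geq m|a|^2$ for all tangent vectors $a$.
\end{proposition}

A geodesic has \emph{rank one} if it carries no nonzero perpendicular parallel Jacobi field. Given a group $G$ of isometries, a geodesic $\sigma$ is \emph{$G$-recurrent} if $g_j\dot\sigma(t_j)\to\dot\sigma(0)$ for some $g_j\in G$ and $t_j\to\infty$. The rank rigidity theorem is due to Ballmann \cite{Ballmann} and Burns--Spatzier \cite{BS} in nonpositive curvature. We need the version of Watkins \cite{Watkins}.

\begin{theorem}\label{th:rank}
Let $M'$ be a complete, simply connected, irreducible, nonflat manifold without focal points. Assume that the $G$-recurrent geodesics are dense for some group $G$ of isometries. Then either $M'$ has a geodesic of rank one, or $M'$ is a symmetric space of noncompact type.
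\end{theorem}

\begin{lemma}\label{le:affine}
Let $b$ be a convex $C^1$ function on a complete manifold. If $b$ is affine along a geodesic $\sigma$, then $\nabla b$ is a parallel Jacobi field along $\sigma$.
\end{lemma}

\begin{proof}
Put $W(t):=\nabla b(\sigma(t))$. Let $Z$ be the Jacobi field of a variation $\sigma_s$ through geodesics. The functions $(b\circ\sigma_s-b\circ\sigma)/|s|$ are convex. Letting $s\to0$ from either side shows that $\pm\langle W,Z\rangle$ are convex. So $\langle W,Z\rangle$ is affine.

Take $Z(t_0)=0$ and $Z'(t_0)=a$. In a parallel frame, $Z(t)=(t-t_0)a+O(|t-t_0|^3)$. It follows that $\langle W(t)-W(t_0),a\rangle=O(|t-t_0|^2)$. Thus $W$ is parallel. For every Jacobi field $Z$ we now have $0=\langle W,Z\rangle''=-\langle R(W,\dot\sigma)\dot\sigma,Z\rangle$, so $W$ is a Jacobi field.
\end{proof}

\begin{lemma}\label{le:net}
Let $M'$ be a de Rham factor of $M$, and let $G$ act cocompactly on $M'$ by isometries. Let $\sigma$ be a $G$-recurrent unit speed geodesic of rank one, and let $O$ be an open neighbourhood of $\{\pm\dot\sigma(0)\}$ in the unit tangent bundle. Fix $r=d(o,\cdot)$ and $r_0>0$. Then there is $R$ such that every ball of radius $R$ contains a point $z$ with $r(z)\geq r_0$ and $\nabla r(z)\in GO$.
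\end{lemma}

\begin{proof}
Otherwise $\nabla r$ avoids $GO$ on a sequence of balls whose radii and distances from $o$ tend to infinity. Move their centres into a compact set by $G$, and subtract constants from the translates of $r$. By \eqref{eq:hess}, a subsequence converges in $C^1_{\rm loc}$ to a convex function $b$. The field $\nabla b$ is a Lipschitz unit vector field and avoids $GO$ everywhere.

The function $b\circ\sigma$ is convex and Lipschitz, so its slope converges as $t\to\infty$. Let $g_j\dot\sigma(t_j)\to\dot\sigma(0)$. After subtracting constants, a subsequence of $b\circ g_j^{-1}$ converges in $C^1_{\rm loc}$ to a convex function $b_\infty$. This function is affine along $\sigma$, and $\nabla b_\infty$ still avoids $O$. Since $\sigma$ has rank one, Lemma \ref{le:affine} gives $\nabla b_\infty=\pm\dot\sigma$ along $\sigma$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:beta}]
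The de Rham factors of $M$ are K\"ahler. On each factor $M'$ we construct a bounded $\beta$ such that $d\beta[a]\geq0$ everywhere, and such that every ball of some fixed radius contains a ball of a fixed smaller radius on which $d\beta[a]\geq c|a|^2$. The sum of the pullbacks of these forms then has the same property on $M$.

A subgroup of finite index in $\pi_1(X)$ preserves the factors. Its image $G$ in the isometry group of $M'$ acts cocompactly. By Poincar\'e recurrence on the corresponding finite cover of $X$, the $G$-recurrent geodesics are dense. If $M'$ is symmetric, its K\"ahler form has a bounded primitive \cite{Gromov}, and we are done. Otherwise Theorem \ref{th:rank} gives a geodesic $\sigma$ of rank one. Having rank one is an open condition, so we may take $\sigma$ to be $G$-recurrent.

\emph{Step 1: strict contraction near $\sigma$.} Let $O_\epsilon$ denote the open $\epsilon$-neighbourhood of $\{\pm\dot\sigma(0)\}$ for the Sasaki metric. Choose $\ell\geq1$ and $\epsilon\in(0,1)$ so that, for $v\in\overline O_{3\epsilon}$, the geodesic $\sigma_v$ with initial vector $v$ has no nonzero perpendicular parallel Jacobi field on $[-\ell,\ell]$. We claim that there is $\kappa<1$ with
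\begin{equation}\label{eq:contract}
|Y(-\ell)|\leq\kappa|Y(\ell)|
\end{equation}
for all $v\in G\overline O_{3\epsilon}$ and all perpendicular Jacobi fields $Y$ along $\sigma_v$ that vanish at some time $\leq-\ell-1$. Indeed, \eqref{eq:hess} gives $Y'=UY$ on $[-\ell,\ell]$, with $U$ symmetric and $0\leq U\leq2$. Hence
$$
\int_{-\ell}^\ell|Y'|^2\leq2\int_{-\ell}^\ell\langle Y',Y\rangle=|Y(\ell)|^2-|Y(-\ell)|^2 .
$$
If the claim failed, a limit of such fields with $|Y(\ell)|=1$ would be parallel. This is excluded by the choice of $\ell$ and $\epsilon$.

\emph{Step 2: the form $\beta$.} Fix $o\in M'$ and put $r:=d(o,\cdot)$. Choose a smooth $f$ with $f=0$ near $0$, $0\leq f'\leq1$, and $f(r)=r-2\ell$ for $r\geq2\ell+1$. For $s\in[0,1]$, let $\Phi_s$ move each point along its geodesic to $o$, from distance $r$ to distance $(1-s)r+sf(r)$. There are no focal points, so each $\Phi_s$ is $1$-Lipschitz. Also $|\partial_s\Phi_s|\leq2\ell$. The homotopy formula gives
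$$
\omega-\Phi_1^*\omega=d\beta,\qquad|\beta|\leq2\ell .
$$
Every complex line contains a unit vector $a$ orthogonal to $\nabla r$. For this vector,
\begin{equation}\label{eq:wirt}
d\beta[a]\geq1-|d\Phi_1(a)|\,|d\Phi_1(Ja)|\geq1-|d\Phi_1(a)|\geq0 .
\end{equation}
Since $d\beta[a]$ is constant on the unit vectors of a complex line, $d\beta[\,\cdot\,]\geq0$.

\emph{Step 3: strict positivity.} By Lemma \ref{le:net}, every ball of some fixed radius contains a point $z$ with $r(z)\geq\ell+2$ and $\nabla r(z)\in GO_\epsilon$. By \eqref{eq:hess}, $\nabla r\in GO_{3\epsilon}$ on $B(z,\epsilon)$. Put $z':=\exp_z(\ell\nabla r)$. Moving towards $o$ by the distance $\ell$ maps $B(z',\epsilon)$ into $B(z,\epsilon)$. So \eqref{eq:contract} and \eqref{eq:wirt} give $d\beta[a]\geq(1-\kappa)|a|^2$ on $B(z',\epsilon)$.
\end{proof}

\subsection{Proof of Theorem An}

We first prove (1) in a form that allows slightly negative bundles.

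\begin{proposition}\label{pr:gap}
For every $A\geq1$ there is $\epsilon(A)>0$ with the following property. If $-\epsilon(A)\,\omega\leq\Theta\leq A\omega$, then $E(\alpha)\geq\epsilon(A)\|\alpha\|^2$ for all compactly supported $L$-valued $(n,q)$-forms with $q\geq1$.
\end{proposition}

\begin{proof}
Suppose that $-\epsilon\omega\leq\Theta\leq A\omega$, $\|\alpha\|=1$ and $E(\alpha)\leq\epsilon$. Then $\|\partial^\phi\gamma\|^2\leq\epsilon$, and \eqref{eq:BK} gives $\|\dbar\gamma\|^2\leq(n+1)\epsilon$. Only the $(1,1)$-part of $d\beta$ contributes to $d\beta\wedge T$. By Proposition \ref{pr:beta} and Stokes' theorem,
$$
\int m|\gamma|^2\leq\int d\beta\wedge T=\int\beta\wedge dT\leq C\int|\gamma|\big(|\dbar\gamma|+|\partial^\phi\gamma|\big)\leq C'\sqrt\epsilon ,
$$
where $C$ and $C'$ depend only on $X$. Lemma \ref{le:LS} now gives $1\leq\Lambda((n+1)\epsilon+C'\sqrt\epsilon)$, with $\Lambda$ depending only on $X$ and $A$. This is false for small $\epsilon$.
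\end{proof}

\begin{proof}[Proof of (2)]
Fix $x$ and use \eqref{eq:psi} with $\tau=\sqrt{1+r^2}-1$. We have $|\nabla\tau|\leq1$, and $0\leq\ddb\tau\leq2\omega$ by \eqref{eq:hess}. On $B(x,1)$ the Hessian comparison theorem gives $\nabla^2r\geq\cot r\cdot(g-dr^2)$, so $\ddb\tau\geq\omega/3$ there. Therefore
$$
-Nt\,\omega\leq\Theta+\ddb\psi\leq(2N+1)\omega\ \text{ on }M,\qquad\Theta+\ddb\psi\geq\omega\ \text{ on }B(x,1).
$$
Put $\epsilon:=\epsilon(2N+1)$ and $t:=\min\{\epsilon/N,1/8\}$. For $(n,1)$-forms, Proposition \ref{pr:gap} and \eqref{eq:BK} give respectively
$$
E_\psi(\alpha)\geq\epsilon\int|\alpha|^2e^{-\psi},\qquad E_\psi(\alpha)\geq\int_{B(x,1)}|\alpha|^2e^{-\psi}-\epsilon\int|\alpha|^2e^{-\psi}.
$$
Their sum is \eqref{eq:apriori}. Lemma \ref{le:peak} applies with $\Psi\leq N/t$, which depends neither on $x$ nor on $L$.
\end{proof}

\begin{proof}[Proof of (3)]
This is the Combes--Thomas argument. Let $\mathcal D:=\dbar+\dbar^*$ act on $L$-valued $(n,*)$-forms. By (1), $\mathcal D^2\geq c$ for $q\geq1$. Since $\dbar$ commutes with $\mathcal D^2$, the nonzero spectrum for $q=0$ also lies in $[c,\infty)$. So the Bergman projection is
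$$
\Pi=\frac1{2\pi i}\oint_{|\zeta|=\sqrt c/2}(\zeta-\mathcal D)^{-1}d\zeta .
$$
Put $f:=c'\min\{d(x,\cdot),d(x,y)\}$. For small $c'>0$ we have $\|e^f\mathcal De^{-f}-\mathcal D\|\leq\sqrt c/4$, and therefore $\|e^f\Pi e^{-f}\|\leq2$. Thus $\Pi$ maps $L^2(B(x,1))$ to $L^2(B(y,1))$ with norm at most $Ce^{-c'd(x,y)}$. Apply \eqref{eq:cauchy} in each variable.
\end{proof}

\section{A gain in the Hessian comparison theorem}

In this section $M$ and $L$ are as in Theorem B. For a unit vector $v$ put $h(v):=-\sec(v,Jv)\in[0,1]$. The first lemma is a computation in the style of Berger's inequalities for the curvature tensor.

\begin{lemma}\label{le:berger}
$-\Ric\,\omega[v]\leq n\sqrt{h(v)}$.
\end{lemma}

\begin{proof}
Let $a$ be a unit vector orthogonal to $v$ and $Jv$. Let $B:=\sec(v,a)+\sec(v,Ja)\leq0$ be their bisectional curvature. The $J$-invariant part of $(v+sa)\wedge(Jv-sJa)$ is $v\wedge Jv-s^2a\wedge Ja$, and a K\"ahler curvature operator vanishes on the other part. Nonpositivity on this plane means
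$$
-h(v)-2s^2B-s^4h(a)\leq0
$$
for all $s$. Hence $|B|\leq\sqrt{h(v)}$. Now sum over a unitary basis containing $v$.
\end{proof}

Fix $x$, and put $r:=d(x,\cdot)$, $\tau:=\log(1+r^2)$ and $w:=(1+r^2)^{-1}$. On $\mathbb C^n$ the smallest eigenvalue of $\ddb\tau$ is $2w^2$. Condition \eqref{eq:mass} improves this to the order $w$ on a large set.

\begin{lemma}\label{le:gain}
We have $2w^2\omega\leq\ddb\tau\leq3\omega$ and $i\partial\tau\wedge\dbar\tau\leq2w\,\omega$. If \eqref{eq:mass} holds, then
\begin{equation}\label{eq:gain}
\Theta+\ddb\tau\geq m\,w\,\omega
\end{equation}
for some $(R+3,\,e^{-CR}\delta^2)$-thick function $m$, where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
Put $v:=\nabla r$ and $V:=\nabla^2r-(g-dr^2)/r$. By Hessian comparison, $0\leq V\leq\coth r-1/r\leq1$. Write $V[a]:=V(a,a)+V(Ja,Ja)$. For a unit vector $a$ at angle $\theta$ to the complex line of $v$, we have $i\partial\tau\wedge\dbar\tau[a]=2r^2w^2\cos^2\theta$ and
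\begin{equation}\label{eq:levi}
\ddb\tau[a]=w\big(2\sin^2\theta+2w\cos^2\theta+rV[a]\big).
\end{equation}
This proves the first assertions. It also gives \eqref{eq:gain} on $B(x,1)$ with $m:=1$.

For $r\geq1$, consider the Hermitian form $Q[a]:=V[a]+\Theta[a]$. Since $0\leq Q\leq3$, we have $Q[a]\geq\frac12\cos^2\theta\,Q[v]-3\sin^2\theta$. By \eqref{eq:levi},
$$
w^{-1}(\Theta+\ddb\tau)[a]\geq2\sin^2\theta+\tfrac13Q[a]\geq\tfrac16Q[v].
$$
So \eqref{eq:gain} holds there with $m:=(\nu+\Theta[v])/6$, where $\nu:=V(Jv,Jv)$.

It remains to prove thickness. If $d(x,y)\leq R+2$, then $B(y,R+3)$ contains $B(x,1)$, whose volume is at least the Euclidean one. Otherwise $r\geq1$ on $B(y,R+1)$. The field $Jv$ is parallel along radial geodesics, so the Riccati equation gives
$$
h(v)=\partial_r\nu+|VJv|^2+2\nu/r\leq{\rm div}(\nu v)+3\nu .
$$
Integrating against a $1$-Lipschitz cutoff function yields $\int_{B(y,R)}h(v)\leq4\int_{B(y,R+1)}\nu$. Since $0\leq\Theta-\Ric\,\omega\leq2n\,\omega$, Lemma \ref{le:berger} gives
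$$
(\Theta-\Ric\,\omega)^n\leq C(\Theta-\Ric\,\omega)[v]\,dV\leq C\sqrt{\Theta[v]+h(v)}\,dV .
$$
By \eqref{eq:mass}, the Cauchy--Schwarz inequality and volume comparison, we obtain $\delta^2\leq Ce^{2nR}\int_{B(y,R+1)}m$.
\end{proof}

\subsection{Proof of Theorem B}

\begin{proof}[Proof of sufficiency and of the estimate]
Use \eqref{eq:psi} with $\tau=\log(1+r^2)$, and put $\mu:=we^{-t\tau}=e^{-(1+t)\tau}\leq1$. By Lemma \ref{le:gain},
$$
\Theta+\ddb\psi\geq(m-2Nt)\mu\,\omega\ \text{ on }M,\qquad\Theta+\ddb\psi\geq\omega\ \text{ on }B(x,1).
$$
The metric $\mu e^{-\phi-\psi}$ on $L$ has curvature at most $(3N+7)\omega$, whatever $t$ is. So Lemma \ref{le:LS} applies to it, with a constant $\Lambda\leq\exp(e^{CR^2}\delta^{-2})$ that does not depend on $t$. Choose $t:=1/(4N\Lambda)$. For $(n,1)$-forms, \eqref{eq:BK} gives
$$
E_\psi(\alpha)\geq\int\big(|\dbar\gamma|^2+(m-2Nt)|\gamma|^2\big)\mu e^{-\psi}\geq2Nt\int|\alpha|^2\mu e^{-\psi},
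$$
and also
$$
E_\psi(\alpha)\geq\int_{B(x,1)}|\alpha|^2e^{-\psi}-2Nt\int|\alpha|^2\mu e^{-\psi}.
$$
The sum is \eqref{eq:apriori}. Lemma \ref{le:peak}, with $\Psi\leq4N^2\Lambda$, gives the bounds for $k_\phi$ and $\omega_\phi^B$.
\end{proof}

\begin{proof}[Proof of necessity]
Assume $k_\phi\geq c>0$ and put $\Xi:=\Theta-\Ric\,\omega\geq0$. Fix $y$, and let $r:=d(y,\cdot)$. Choose a holomorphic section $u$ with $\|u\|=1$ and $|u(y)|^2\geq c$. By \eqref{eq:cauchy}, $|u|^2\geq e^{-1}c$ on $B(y,s)$ for some $s=s(n,c)\in(0,1)$.

Let $R$ be a positive integer. For some $j\in\{1,\dots,R\}$, the integral of $|u|^2$ over $\{j-1<r<j+1\}$ is at most $2/R$. If $R=R(n,c)$ is large, then \eqref{eq:cauchy} gives $|u|^2\leq e^{-4}c$ on $\{r=j\}$. The function
$$
\varphi:=\log(|u|^2/c)+2+r^2/R^2
$$
is at least $1$ on $B(y,s)$ and at most $-1$ on $\{r=j\}$. Moreover $\Xi+\ddb\varphi\geq2\omega/R^2$.

On $B(y,j)$, let $\tilde\varphi$ be a regularized maximum of $\varphi$ and $0$ that equals the maximum where $|\varphi|\geq1/2$. It is smooth and compactly supported, and $\Xi+\ddb\tilde\varphi\geq0$. Stokes' theorem gives
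$$
\int_{B(y,R)}\Xi^n\geq\int_{B(y,j)}(\Xi+\ddb\tilde\varphi)^n\geq\int_{B(y,s)}(2\omega/R^2)^n .
$$
The last integral has a positive lower bound independent of $y$.
\end{proof}

\section{An isoperimetric inequality for the Ricci form}

Let $X$ be a compact K\"ahler surface with $-1\leq\sec\leq0$, whose universal cover $M$ has no Euclidean factor. Write $\Ric\,\omega=d\alpha_0$ on $M$. Constants $C$ now depend on $X$.

\begin{proposition}\label{pr:iso}
Let $\Gamma$ be a smooth embedded closed curve in $M$, and let $\ell$ be the sum of its length and its total curvature. Then $|\int_\Gamma\alpha_0|\leq C\ell$.
\end{proposition}

A minimal disc spanning $\Gamma$ can have area of order $\ell^2$. But $c_1$ is concentrated near its complex points, as in the formulas of Webster \cite{Webster} and Wolfson \cite{Wolfson}, and we show that the nearly complex part has area $O(\ell)$.

\begin{proof}
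\emph{Step 1: the bundle of planes.} Let $\pi:\mathcal G\to X$ be the bundle of oriented real tangent planes. For $P\in\mathcal G$ with oriented orthonormal basis $e_1,e_2$, put $\omega(P):=\omega(e_1,e_2)$. Then $P$ is a complex line exactly when $|\omega(P)|=1$.

By Theorem An, $k_0$ descends to a smooth positive function on $X$, and $-\Ric\,\omega+\ddb\log k_0\geq c\,\omega$. For a complex line $P$, Lemma \ref{le:berger} therefore gives
$$
c\leq2|\sec P|^{1/2}+\tfrac12\tr_P\nabla^2\log k_0 .
$$
By the inequality of arithmetic and geometric means and by compactness, there are a multiple $F$ of $\log k_0$ and an $\epsilon>0$ with
\begin{equation}\label{eq:near}
1\leq C|\sec P|+\tr_P\nabla^2F\qquad\text{whenever }|\omega(P)|\geq1-2\epsilon .
\end{equation}

The complex exterior product $e_1\wedge_{\mathbb C}e_2$ is a section of $\pi^*K_X^{-1}$ that vanishes only at complex lines. This is where $n=2$ is used. So $\pi^*\Ric\,\omega$ is exact away from the complex lines. Cutting off a primitive, we get smooth forms $\sigma$ and $\vartheta$ on $\mathcal G$ with
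\begin{equation}\label{eq:trans}
\pi^*\Ric\,\omega=d\sigma+\vartheta,\qquad{\rm supp}\,\vartheta\subset\{|\omega(P)|\geq1-\epsilon\}.
\end{equation}
Let $\chi:\mathcal G\to[0,1]$ be a smooth function of $\omega(P)$ that equals $1$ where $|\omega(P)|\geq1-\epsilon$ and $0$ where $|\omega(P)|\leq1-2\epsilon$.

\emph{Step 2: a minimal disc.} The curve $\Gamma$ bounds a conformal harmonic map $u:\overline{\mathbb D}\to M$ by \cite{Morrey}. It is smooth up to the boundary and has finitely many branch points \cite{HH}. Integrals below refer to the induced metric $\lambda^2|dz|^2$. Let $P$ denote the tangent plane and $\II$ the second fundamental form. The Gauss curvature is $\sec P-|\II|^2/2\leq0$. In the Gauss--Bonnet formula, branch points contribute further negative curvature \cite{Kaul}, and the geodesic curvature of the boundary is at most the curvature of $\Gamma$. Hence
\begin{equation}\label{eq:GB}
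\int_{\mathbb D}\big(|\sec P|+\tfrac12|\II|^2\big)\leq\ell .
\end{equation}

We need a Lipschitz function $\zeta:\mathbb D\to[0,1]$, compactly supported away from the boundary and the branch points, with
\begin{equation}\label{eq:cut}
{\rm Area}\{\zeta<1\}+\int_{\mathbb D}|\nabla\zeta|^2\leq C\ell .
\end{equation}
The function $\log\lambda^2$ is subharmonic, hence so is $\log(\lambda^2+s^2)$ for $s>0$. Thus $(\lambda^2+s^2)|dz|^2$ is a smooth metric of nonpositive curvature. For small $s$ its boundary length is at most $2\ell$. In such a disc the inner parallel curves are no longer than the boundary, by the Fiala--Hartman inequality (\cite{Hartman}, \cite[\S3]{BZ}). So if $d_s$ is the distance to the boundary in this metric, the set $\{d_s\leq2\}$ has area at most $4\ell$.

The new metric dominates the old one, and the Dirichlet integral is conformally invariant. Therefore $\min\{1,(d_s-1)_+\}$ satisfies \eqref{eq:cut}. Points have zero capacity, so we can also make this function vanish near the branch points. This gives $\zeta$.

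\emph{Step 3: the nearly complex part.} Regard $P$ as a map from the unbranched part of $\mathbb D$ to $\mathcal G$. Then $|dP|\leq C(1+|\II|)$. Since $\omega$ is parallel, $\chi(P)$ satisfies the better bound $|\nabla\chi(P)|\leq C|\II|$. By \eqref{eq:GB} and \eqref{eq:cut}, the function $\xi:=\zeta\,\chi(P)$ has $\int|\nabla\xi|^2\leq C\ell$.

Minimality gives $\Delta(F\circ u)=\tr_P\nabla^2F$. Multiply \eqref{eq:near} by $\xi^2$ and integrate by parts:
$$
\int\xi^2\leq C\ell+C\int\xi|\nabla\xi|\leq C'\ell+\frac12\int\xi^2 .
$$
Hence $\int\xi^2\leq C\ell$.

\emph{Step 4: conclusion.} By \eqref{eq:trans} and Stokes' theorem,
$$
\int_\Gamma\alpha_0=\int_{\mathbb D}(1-\zeta^2)\,u^*\Ric\,\omega-\int_{\mathbb D}d(\zeta^2)\wedge P^*\sigma+\int_{\mathbb D}\zeta^2P^*\vartheta .
$$
The three terms are bounded in absolute value by
$$
C\,{\rm Area}\{\zeta<1\},\qquad C\int_{\{\zeta<1\}}|\nabla\zeta|(1+|\II|),\qquad C\int\xi^2(1+|\II|^2).
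$$
Each of these is at most $C\ell$, by \eqref{eq:GB}, \eqref{eq:cut} and Step 3.
\end{proof}

\subsection{Proof of Theorem A}

\begin{proof}
A K\"ahler hyperbolic manifold contains no entire curve \cite{Gromov}, so its universal cover has no Euclidean factor.

Conversely, assume that $M$ has no Euclidean factor. By Theorem An, $\omega_0^B=-\Ric\,\omega+\ddb\log k_0$ is the lift of a K\"ahler form on $X$, and $d\log k_0$ is bounded. So it suffices to find a bounded primitive of $\Ric\,\omega$. This follows from Proposition \ref{pr:iso} by a standard duality, which we spell out.

Let $\{x_i\}$ be a maximal $1$-separated subset of $M$. Join two of its points by a geodesic edge if their distance is at most $4$. A closed path with $k\geq3$ edges can be made embedded by moving its vertices slightly, and smooth by rounding its corners. The resulting curve has $\ell\leq8k$. So for some $C_0$, the integral of $\alpha_0$ over every closed path with $k$ edges is at most $C_0k$ in absolute value.

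Give the edge from $x_i$ to $x_j$ the weight $C_0+\int_{[x_i,x_j]}\alpha_0$. Closed paths have nonnegative weight. Hence the infimum $c_j$ of the weights of all paths from $x_0$ to $x_j$ is finite, and for every edge
$$
\Big|c_j-c_i-\int_{[x_i,x_j]}\alpha_0\Big|\leq C_0 .
$$
On $B(x_i,2)$ put $f_i(y):=c_i+\int_{[x_i,y]}\alpha_0$. Then $\alpha_0-df_i$ is the radial primitive of $\Ric\,\omega$ centred at $x_i$, so it is uniformly bounded. On overlaps we have $|f_i-f_j|\leq C$, by Stokes' theorem on the triangle $x_ix_jy$.

Let $\{\varphi_i\}$ be a smooth partition of unity subordinate to these balls, with uniformly bounded gradients. On $B(x_j,2)$,
$$
\alpha_0-d\Big(\sum_i\varphi_if_i\Big)=\sum_i\varphi_i(\alpha_0-df_i)-\sum_i(f_i-f_j)\,d\varphi_i .
$$
The cover has bounded multiplicity, so this primitive of $\Ric\,\omega$ is bounded.
\end{proof}

\end{document}
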